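\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\def\zz{{\bf Z}}
\def\qq{{\bf Q}}
\def\rr{{\bf R}}
\def\ff{{\bf F}}
\def\co{\colon\thinspace}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calw}{\mathcal{W}}

\title{Embedding 3--Manifolds in 4--Space: Signatures and Undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hantzsche found that not every closed orientable 3--manifold embeds in $\rr^4$, and many further obstructions have been discovered since. We prove that no algorithm decides whether a closed orientable 3--manifold has a topological embedding, locally flat or otherwise, in $\rr^4$. From a system of Diophantine equations we build a 3--manifold that embeds exactly when the system has an integer solution.

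The result remains true when $\rr^4$ is replaced by any closed oriented 4--manifold with vanishing first Betti number, and when only hyperbolic 3--manifolds are considered. In particular, topological embeddability of 3--dimensional simplicial complexes in $\rr^4$ is undecidable.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the question of which closed 3--manifolds embed in 4--space. We show that in the topological category the question has no algorithmic answer. The embeddings we construct come from Freedman's surgery theory. The obstruction is a sum of signatures, designed so that its terms cannot cancel. In the last section the result is carried over to wild embeddings and to hyperbolic manifolds. Until then, all embeddings are topological and locally flat. Closed manifolds are connected and oriented, and 3--manifolds are given by triangulations.

\vskip.1in
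\noindent{\em Embeddings in 4--Space.} Every closed 3--manifold embeds in $\rr^5$. Determining which ones embed in $\rr^4$, or equivalently in $S^4$, is Problem 3.20 of Kirby's list~\cite{kirby}. The first obstruction, due to Hantzsche~\cite{han}, is homological. Gilmer and Livingston~\cite{gil-liv} brought Casson-Gordon signatures to the problem, and Kawauchi~\cite{kaw} used signatures to obstruct embeddings in arbitrary 4--manifolds. Obstructions based on cup products and nilpotent quotients appear in~\cite{hil, niu}. In the positive direction, Freedman~\cite{fre} proved that every homology sphere embeds. Complete answers are known for special families, such as those of~\cite{cri-hil}. To our knowledge it has remained open whether the general problem is decidable.

\begin{thm}\label{mainthm} Let $V$ be $\rr^4$, or any closed topological 4--manifold with $b_1(V)=0$. There is no algorithm that decides whether a closed 3--manifold embeds in $V$. Moreover, the closed 3--manifolds that do not embed in $V$ cannot be recursively enumerated.
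\end{thm}

Thus no effectively given list of computable obstructions, even an infinite one, can be complete. Theorem~\ref{mainthm} will follow from the unsolvability of Hilbert's tenth problem and the next result.

\begin{thm}\label{reduction} Fix integers $n\ge 1$ and $r\ge 0$. There is an integer $b$ and an algorithm that converts each finite system $\cale$ of integer polynomial equations of degree at most two in $n$ unknowns into a closed 3--manifold $M_\cale$, with $H_1(M_\cale)\cong\zz^b$, such that:
\begin{enumerate}
\item If $\cale$ has an integer solution, then $M_\cale$ embeds in $\rr^4$.
\item If $M_\cale$ embeds in a closed 4--manifold $V$ for which $b_1(V)=0$ and $H^2(V)$ can be generated by $r$ elements, then $\cale$ has an integer solution.
\end{enumerate}
\end{thm}

\vskip.1in
\noindent{\em Simplicial Complexes and Hyperbolic Manifolds.} Matou\v{s}ek, Tancer and Wagner~\cite{mtw} studied the problem of deciding whether a $k$--dimensional complex has a piecewise linear embedding in $\rr^d$. They showed that it is undecidable for $k=d-1$ and $k=d$ when $d\ge5$. For $d=3$ it is decidable~\cite{mstw}. For $d=4$ and $2\le k\le 4$ they proved NP--hardness and left decidability open. We obtain the following for topological embeddings.

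\begin{cor}\label{wild} There is no algorithm that decides whether a finite 3--dimensional simplicial complex is homeomorphic to a subset of $\rr^4$.
\end{cor}

\begin{cor}\label{hyp} Theorem~\ref{mainthm} remains true if only hyperbolic 3--manifolds are considered.
\end{cor}

We do not know whether the embeddings in Theorem~\ref{reduction} can be made smooth, and the smooth and piecewise linear decision problems are not settled here.

\vskip.1in
\noindent{\em Signatures That Cannot Cancel.} Our obstruction is modeled on the argument by which Kim and Livingston~\cite{kim-liv}, building on Gilmer~\cite{gil}, computed the 4--genus of mutant knots. There, duality forces some character to extend over a 4--manifold, with no control over which character it is. They arrange that the associated signature is a sum of terms of a single sign, each either zero or very large, so that any character leads to a contradiction.

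We use the same device to impose equations. Each equation contributes nonnegative terms to a signature, and one of these is very large whenever the equation fails in a nilpotent quotient of the fundamental group of a suitable side of the embedding. The unknowns record the way in which $H_1(M_\cale)$ splits between the two sides.

Several other ingredients are borrowed. Cochran and Teichner~\cite{coc-tei} introduced the practice of making signatures exceed the Cheeger-Gromov bound. Embedding a 3--manifold by dividing a surgery link into two unlinks is a standard construction; see~\cite{gil-liv, hil}. Lemma~\ref{realize} is a variant of Wall's realization of forms by self-intersections; see~\cite[Section 11.3]{fre-qui}. The encoding of arithmetic by commutators goes back to Mal'cev and Roman'kov; see~\cite{dls}. Hilbert's tenth problem was applied to extension problems for maps in~\cite{ckmvw}, and proposed as a route to high dimensional embedding problems in~\cite{fwz}.

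\section{Background on Signatures and Surgery}

Homology has integer coefficients unless others are shown. The lower central series of a group $G$ is written $G=\gamma_1G\supset\gamma_2G\supset\cdots$. A bar denotes the involution of $\zz[G]$ induced by $g\mapsto g^{-1}$.

A hermitian matrix over $\zz[\Gamma]$ has an $L^2$--signature $\sigma^{(2)}$, defined using the group von Neumann algebra $\caln\Gamma$. It is the trace of the positive spectral projection minus the trace of the negative one. The trace of an element of $\zz[\Gamma]$ is its coefficient at the identity.

To a closed 3--manifold $M$ and a homomorphism $\phi\co\pi_1(M)\to\Gamma$ is associated the von Neumann invariant $\rho(M,\phi)\in\rr$. If $W$ is a compact oriented topological 4--manifold with a homomorphism $\phi\co\pi_1(W)\to\Gamma$, then
\begin{equation}\label{defect}
\rho(\partial W,\phi)=\sigma^{(2)}(W,\phi)-\sigma(W).
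\end{equation}
Here $\sigma^{(2)}(W,\phi)$ is the $L^2$--signature of the intersection form on $H_2(W;\caln\Gamma)$, and the left side is summed over the boundary components. See~\cite{cot, cha14} for these facts. We need two bounds.

\begin{thm}[Cheeger-Gromov~\cite{che-gro}]\label{cg} For each closed 3--manifold $M$ there is a constant $c(M)$ such that $|\rho(M,\phi)|\le c(M)$ for every $\phi$.
\end{thm}

\begin{thm}[Cha~\cite{cha08, cha14}]\label{bound} Let $W$ be a compact connected oriented topological 4--manifold with boundary $M$. If $\phi\co\pi_1(M)\to\Gamma$ extends over $W$ and $\Gamma$ is poly-(torsion free abelian), then $|\rho(M,\phi)|\le 2b_2(W)$.
\end{thm}

Theorem~\ref{bound} applies in particular to torsion free nilpotent groups, the only ones we use. Embeddings will be constructed with the following result of Freedman and Quinn~\cite{fre-qui}, in the form given in~\cite[Section 2.1]{prt}. It holds for all good fundamental groups, and nilpotent groups are good. We write $\lambda$ for the equivariant intersection form. On an oriented manifold $\lambda$ determines the reduced self-intersection numbers, so these are omitted from the hypotheses.

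\begin{thm}[Hyperbolic Embedding Theorem]\label{fq} Let $W$ be a compact connected oriented 4--manifold with nilpotent fundamental group. Suppose that $S_1,S_1',\ldots,S_h,S_h'\in\pi_2(W)$ satisfy
$$\lambda(S_i,S_j')=\delta_{ij},\qquad \lambda(S_i,S_j)=\lambda(S_i',S_j')=0$$
in $\zz[\pi_1(W)]$ for all $i$ and $j$. Then $W$ is homeomorphic to $W'\,\#\,h(S^2\times S^2)$ for some topological 4--manifold $W'$.
\end{thm}

We also use Freedman's theorem that a homotopy 4--sphere is homeomorphic to $S^4$~\cite{fre}, and Stallings' theorem~\cite{sta}: a homomorphism of groups that is bijective on $H_1$ and surjective on $H_2$ induces isomorphisms of all the quotients $G/\gamma_kG$.

\section{The Building Blocks}\label{blocks}

Let $L=U\cup R$ be a link in $S^3$ with vanishing linking numbers, divided into two sublinks. Let $M_0$ be the result of 0--surgery on $L$ and set $\pi=\pi_1(M_0)$. Denote by $I\subset\zz[\pi]$ the set of finite sums of elements $\pm g(1-a)$, where $g\in\pi$ and $a$ is a based meridian of a component of $U$. For $q=\bar q$ write
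$$H(q)=\begin{pmatrix} q&1\\ 1&q\end{pmatrix}.$$

Given a link $\calc\subset S^3-L$, its {\em trace} $T$ is the result of adding 2--handles to $M_0\times[0,1]$ along $\calc\times\{1\}$, with framing 0 as measured in $S^3$. We orient $T$ so that $\partial T=M\sqcup-M_0$, where $M$ is 0--surgery on $L\cup\calc$.

\begin{lem}\label{realize} Given $z_1,\ldots,z_h\in I$, there is a link $\calc=C_1\cup C_1'\cup\cdots\cup C_h\cup C_h'$ in $S^3-L$ with the following properties.
\begin{enumerate}
\item In $S^3-R$, the link $\calc$ is isotopic to $h$ Hopf links lying in disjoint balls.
\item Each component of $\calc$ is null homotopic in $M_0$. The cores of the 2--handles of $T$, together with null homotopies, form spheres $S_1,S_1',\ldots,S_h,S_h'$ whose intersection matrix over $\zz[\pi]$ is $\bigoplus_j H(z_j+\bar z_j)$.
\end{enumerate}
\end{lem}

\begin{proof} Begin with $h$ Hopf links in disjoint balls near the base point. With suitable orientations these satisfy the lemma when all $z_j=0$. It suffices to show how to add $\pm(y+\bar y)$, where $y=g(1-a)$, to a single diagonal entry, while preserving (1) and all other entries. Let $C$ be the corresponding component and $S$ its sphere.

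Push a finger of $C$ around a loop representing $g$, avoiding the rest of $L\cup\calc$, and pass its tip through $C$. This is a crossing change, and the track of the homotopy has a single double point, with group element $g$. The double point can be given either sign by adding a half twist to the finger.

At the new clasp there is a short arc from $C$ to itself along which a second crossing change would undo the first. Its double point would have group element $g$ and the opposite sign. Modify this arc by pushing a finger of it back to the base point, out along the basing path of $a$, and across $U$. Make the second crossing change along the modified arc. Its double point now has group element $ga$.

Add the tracks of the two homotopies to the null homotopy of $C$, and add product annuli to the null homotopies of the other components. No new intersections between distinct spheres appear. The self-intersection number of $S$ changes by $\pm(g-ga)$. Since the two double points have opposite signs and the framing is kept at 0, the normal Euler number of $S$ is unchanged. Hence $\lambda(S,S)$ changes by $\pm(y+\bar y)$.

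If $U$ is erased, the finger in the second arc retracts, and the second crossing change undoes the first. So the isotopy class of $\calc$ in $S^3-R$ has not changed.
\end{proof}

This construction is algorithmic when the $z_j$ are written in terms of words in the Wirtinger generators of $L$. The next lemma is the reason that there will be no cancellation.

\begin{lem}\label{positive} Let $w$ and $a$ be elements of a group $\Gamma$, and set $u=(1-w)(1-a)$ and $q=2\bar uu$. Then $\sigma^{(2)}(H(q))\ge0$. If $w\ne1$ and $a\ne1$, then $\sigma^{(2)}(H(q))>1/16$.
\end{lem}

\begin{proof} A constant unitary change of basis diagonalizes $H(q)$, with entries $q+1$ and $q-1$. Since $\|u\|\le4$, the spectrum of $q$ lies in $[0,32]$. Thus $q+1$ has $L^2$--signature 1. Let $\nu$ be the trace of the spectral projection of $q$ for the interval $(1,32]$. The $L^2$--signature of $q-1$ is at least $\nu-(1-\nu)$, and so
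$$\sigma^{(2)}(H(q))\ge2\nu\ge0.$$

Suppose that $w\ne1$ and $a\ne1$. The coefficient of the identity in $u=1-w-a+wa$ is then positive. The trace of $\bar uu$ is the sum of the squares of the coefficients of $u$, so the trace of $q$ is at least 2. On the other hand, that trace is at most $(1-\nu)+32\nu$. Hence $\nu\ge1/31$, and $2\nu>1/16$.
\end{proof}

\section{The Basic Examples}\label{examples}

Fix $n$ and $r$ as in Theorem~\ref{reduction}, and set
$$\ell=r(2n+3)+2.$$
For embeddings in $\rr^4$ one may take $r=0$ and $\ell=2$ throughout.

\subsection{The Initial Manifold}
Let $N$ be the free nilpotent group of class two and rank $\ell$:
$$N=\langle\, a_1,\ldots,a_\ell\mid [[a_i,a_j],a_k]=1\ \text{ for all } i,j,k\,\rangle.$$
Let $U$ be the $\ell$--component unlink, drawn as the closure of a trivial braid, with meridians $a_1,\ldots,a_\ell$ freely generating $\pi_1(S^3-U)$. Choose disjoint balls, one for each relator of $N$, each meeting $U$ in a trivial $\ell$--strand segment of the braid. In each ball place a curve that misses $U$ and represents the corresponding relator. After changing self-crossings we may assume that each of these curves is unknotted.

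Let $R$ consist of these curves together with $n\ell+r+1$ further unknots, split from each other and from everything else. Then $R$ is an unlink. Denote the meridians of the further unknots by
$$x_{\mu,i}\quad(1\le\mu\le n,\ 1\le i\le\ell)\qquad\text{and}\qquad s_0,\ldots,s_r.$$
Let $M_0$ be 0--surgery on $L=U\cup R$, let $\pi=\pi_1(M_0)$, and let $b$ be the number of components of $L$. None of these depends on $\cale$.

\begin{lem}\label{base} The linking numbers of $L$ vanish, so its meridians form a basis of $H_1(M_0)\cong\zz^b$. All triple cup products of classes in $H^1(M_0;\qq)$ vanish.
\end{lem}

\begin{proof} Each component of $R$ lies in the third term of the lower central series of the group of the complement of the other components, since this is already so within its own ball. Hence all linking numbers and all of Milnor's triple linking numbers that involve a component of $R$ vanish. The rest vanish because $U$ is an unlink. For 0--surgery on a link with vanishing linking numbers, the triple cup products are given, up to sign, by the triple linking numbers.
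\end{proof}

\subsection{Equations as Words}
Call the unknowns $k_1,\ldots,k_n$ and set $k_0=1$. Each equation of $\cale$ can be written as
$$f(k)=\sum_{0\le\mu,\nu\le n}c_{\mu\nu}k_\mu k_\nu=0,\qquad c_{\mu\nu}\in\zz.$$
Set $x_{0,i}=a_i$. Let $\calw$ be the following finite list of words, regarded as elements of $\pi$.
\begin{enumerate}
\item[(i)] The letters $s_0,\ldots,s_r$.
\item[(ii)] The words $[x_{\mu,i},a_j]\,[x_{\mu,j},a_i]$, for $1\le\mu\le n$ and $1\le i,j\le\ell$.
\item[(iii)] The words $\prod_{\mu,\nu}[x_{\mu,i},x_{\nu,j}]^{c_{\mu\nu}}$, for each equation of $\cale$ and $1\le i,j\le\ell$. The order of the factors is immaterial.
\end{enumerate}
Notice that each word involves at most $2n+2$ different letters, however large $\ell$ is.

\subsection{The Manifold $M_\cale$}
With $c(M_0)$ as in Theorem~\ref{cg}, fix an integer
$$m\ge16\bigl(c(M_0)+2(b+r)\bigr).$$
For $w\in\calw$ and $1\le i\le\ell$ put $u_{w,i}=(1-w)(1-a_i)$. The elements $\bar u_{w,i}u_{w,i}$ lie in $I$. Apply Lemma~\ref{realize} to the list in which each of them is repeated $m$ times. This gives a link $\calc$ with $2h$ components and trace $T$. We define $M=M_\cale$ to be 0--surgery on $L\cup\calc$. The constant $m$ depends only on $n$ and $r$, so a triangulation of $M$ can be computed from $\cale$.

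We have $\pi_1(T)=\pi$, and the spheres in $T$ have intersection matrix
\begin{equation}\label{form}
\bigoplus_{w\in\calw}\ \bigoplus_{i=1}^{\ell}\ H(2\bar u_{w,i}u_{w,i})^{\oplus m}.
\end{equation}

\begin{lem}\label{nilp} The inclusion $M\to T$ induces isomorphisms $\pi_1(M)/\gamma_k\pi_1(M)\cong\pi/\gamma_k\pi$ for all $k$. In particular $H_1(M)\cong\zz^b$. The cup product of any two classes in $H^1(M;\qq)$ is zero.
\end{lem}

\begin{proof} Over $\zz$ the matrix~\eqref{form} becomes a sum of copies of $H(0)$, which is unimodular. So the span of the spheres in $H_2(T)$ maps isomorphically onto $H_2(T,M)\cong H^2(T,M_0)$. Also $H_1(T,M)\cong H^3(T,M_0)=0$. It follows that $H_1(M)\to H_1(T)$ is an isomorphism, and that $H_2(T)$ is generated by the spheres and the image of $H_2(M)$. Spheres vanish in $H_2(\pi)$, so $H_2(\pi_1(M))\to H_2(\pi)$ is onto. Stallings' theorem gives the first statement.

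Restriction identifies $H^1(T;\qq)$ with both $H^1(M;\qq)$ and $H^1(M_0;\qq)$, and $M$ and $M_0$ are homologous in $T$. By Lemma~\ref{base}, triple cup products vanish on $M$. The last statement follows by Poincar\'e duality.
\end{proof}

By this lemma, any homomorphism $\phi$ from $\pi_1(M)$ to a nilpotent group extends uniquely over $\pi$. We use the same letter for the extension.

\begin{thm}\label{either} Suppose that $M$ bounds a compact connected oriented topological 4--manifold $W$ with $b_2(W)\le b+r$. Let $\phi\co\pi_1(M)\to\Gamma$ be a homomorphism to a torsion free nilpotent group that extends over $W$. Then either $\phi(a_i)=1$ for all $i$, or $\phi(w)=1$ for all $w\in\calw$.
\end{thm}

\begin{proof} The trace $T$ is homotopy equivalent to the wedge of $M_0$ and the $2h$ spheres, and classes coming from $M_0$ pair trivially with all classes. Therefore $\sigma(T)=0$, and $\sigma^{(2)}(T,\phi)$ is the $L^2$--signature of the image of~\eqref{form} under $\phi$. By~\eqref{defect},
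$$\rho(M,\phi)=\rho(M_0,\phi)+m\sum_{w,i}\sigma^{(2)}\bigl(H(\phi(2\bar u_{w,i}u_{w,i}))\bigr).$$
According to Lemma~\ref{positive}, every term in the sum is nonnegative. If $\phi(a_i)\ne1$ and $\phi(w)\ne1$ for some $i$ and $w$, then one term exceeds $1/16$. In that case
$$\rho(M,\phi)>-c(M_0)+m/16\ge2(b+r),$$
which contradicts Theorem~\ref{bound}.
\end{proof}

\section{Proof of Theorem~\ref{reduction}}

\subsection{Solutions Give Embeddings}
Let $k_1,\ldots,k_n$ be an integer solution of $\cale$. We build two 4--manifolds bounded by $M$ whose union is $S^4$.

Form $X$ by removing from $B^4$ neighborhoods of standard disks bounded by $U$ and adding 0--framed 2--handles along $R$. Form $Y$ in the same way, with the roles of $U$ and $R$ exchanged. Both have boundary $M_0$, and counting handles gives
$$\chi(X)+\chi(Y)=2.$$
We have $\pi_1(X)=N$, and the inclusion of the boundary sends $a_i$ to $a_i$ and kills the meridians of $R$. The map $\pi\to\pi_1(Y)$ is onto and kills every $a_i$.

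The solution enters by changing the identification of $M_0$ with $\partial X$. Each $x_{\mu,i}$ generates the fundamental group of an $S^1\times S^2$ summand of $M_0$. Sliding one foot of that summand around the loop $a_i^{k_\mu}$ gives an orientation preserving homeomorphism of $M_0$. It takes $x_{\mu,i}$ to $x_{\mu,i}a_i^{k_\mu}$ and fixes the other free factors of $\pi$. Identify $M_0$ with $\partial X$ by the composite of all these slides. The inclusion then induces a homomorphism $\psi\co\pi\to N$ with
$$\psi(a_i)=a_i,\qquad\psi(x_{\mu,i})=a_i^{k_\mu},\qquad\psi(s_j)=1.$$
Commutators in $N$ are central and bilinear. So a word of type (ii) maps to $[a_i,a_j]^{k_\mu}[a_j,a_i]^{k_\mu}=1$, and a word of type (iii) maps to $[a_i,a_j]^{f(k)}=1$. Thus $\psi$ kills all of $\calw$.

Consider $X\cup_{M_0}T$. The 2--handles of $T$ are attached along null homotopic curves, so its fundamental group is $N$. Since $\psi(u_{w,i})=0$ for all $w$ and $i$, the matrix~\eqref{form} becomes a sum of copies of $H(0)$ over $\zz[N]$. By Theorem~\ref{fq},
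$$X\cup_{M_0}T\cong X'\,\#\,h(S^2\times S^2),\qquad\partial X'=M.$$

Next consider $Y\cup_{M_0}T$, with the original identification of $\partial Y$ with $M_0$. It is obtained from the exterior of the disks bounded by $R$ by adding 0--framed 2--handles along $\calc$ and $U$. Add the handles along $\calc$ first. By Lemma~\ref{realize}(1), their effect is to form an interior connected sum with $h$ copies of $S^2\times S^2$. Adding the handles along $U$ afterwards, we find that
$$Y\cup_{M_0}T\cong Y'\,\#\,h(S^2\times S^2),\qquad\partial Y'=M.$$

Let $\Sigma=X'\cup_M-Y'$. Since $\chi(X')=\chi(X)$ and $\chi(Y')=\chi(Y)$, we have $\chi(\Sigma)=2$. The map $\pi_1(M)\to\pi_1(T)=\pi$ is onto, because $T$ is also built from $M$ by adding 2--handles. The maps from $\pi_1(M)$ to $\pi_1(X')=N$ and to $\pi_1(Y')=\pi_1(Y)$ both factor through it. Hence $\pi_1(\Sigma)$ is the pushout of
$$N\overset{\psi}{\longleftarrow}\pi\longrightarrow\pi_1(Y).$$
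The right hand map is onto, so the pushout is a quotient of $N$. That map also kills the $a_i$, whose images generate $N$. So $\Sigma$ is simply connected, and having Euler characteristic 2, it is a homotopy sphere. By Freedman's theorem $\Sigma\cong S^4$. It contains $M$ as a bicollared submanifold, and removing a point not on $M$ proves (1).

\subsection{Embeddings Give Solutions}
Suppose that $M\subset V$, with $V$ as in (2). Let $d$ be the minimal number of generators of the finite group $H_1(V)$. Since $H^2(V)\cong\zz^{b_2(V)}\oplus H_1(V)$, we have $b_2(V)+d\le r$.

Because $b_1(V)=0$, the submanifold $M$ separates $V$ into two compact connected manifolds $P$ and $Q$. Consider the Mayer-Vietoris sequence
\begin{multline*}
H_2(M)\to H_2(P)\oplus H_2(Q)\to H_2(V)\\
\to H_1(M)\to H_1(P)\oplus H_1(Q)\to H_1(V)\to0.
\end{multline*}
Let $A$ and $B$ be the quotients of $H_1(P)$ and $H_1(Q)$ by their torsion subgroups. The sequence has three consequences.
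\begin{enumerate}
\item[(a)] Both $b_2(P)$ and $b_2(Q)$ are at most $b+r$. Thus Theorem~\ref{either} applies to $P$ and to $Q$, suitably oriented.
\item[(b)] The cokernels of the maps from $H_2(M;\qq)$ to $H_2(P;\qq)$ and to $H_2(Q;\qq)$ have dimension at most $r$.
\item[(c)] For every field $\ff$, the kernel of $H_1(M)\otimes\ff\to(A\oplus B)\otimes\ff$ has dimension at most $r$.
\end{enumerate}
For (c), note that $H_1(M)\to A\oplus B$ is a map of free abelian groups whose kernel has rank at most $b_2(V)$ and whose cokernel is generated by $d$ elements, and put it in Smith normal form.

\vskip.1in
\noindent{\em Step 1: The $a_i$ survive on only one side.} The $r+1$ classes $s_j$ are independent in $H_1(M)$. By (c), one of them has nonzero image in $A$ or in $B$. Name the sides so that its image in $B$ is nonzero. Since $s_j\in\calw$, Theorem~\ref{either}, applied to $\pi_1(Q)\to B$, shows that every $a_i$ vanishes in $B$. The $a_i$ are part of a basis of $H_1(M)$. So by (c), they span a subspace of $A\otimes\ff$ of dimension at least $\ell-r$, for every field $\ff$.

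\vskip.1in
\noindent{\em Step 2: The words vanish on that side.} Let $G=\pi_1(P)$, and let $\Gamma$ be the quotient of the nilpotent group $G/\gamma_3G$ by its torsion subgroup. It maps onto $A$, so some $a_i$ is nontrivial in $\Gamma$. By Theorem~\ref{either}, every $w\in\calw$ is trivial in $\Gamma$.

We use the same names for the letters and for their images in $A_\qq=A\otimes\qq$. For a word $w$ of type (ii) or (iii), define $\omega(w)\in\Lambda^2A_\qq$ by replacing each commutator $[y,z]$ with $y\wedge z$ and adding. The five term exact sequence of the extension $\gamma_2G\to G\to H_1(P)$ gives an exact sequence
$$H_2(P;\qq)\to\Lambda^2A_\qq\to(\gamma_2G/\gamma_3G)\otimes\qq\to0.$$
Here the first map is dual to the cup product and the second takes $y\wedge z$ to $[y,z]$. Since $w$ has finite order in $G/\gamma_3G$, the class $\omega(w)$ lies in the image of the first map. By Lemma~\ref{nilp}, that map vanishes on classes coming from $H_2(M;\qq)$. Hence, by (b), the classes $\omega(w)$ span a space of dimension at most $r$.

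Choose at most $r$ words whose classes span this space, and let $Z\subset A_\qq$ be the span of the letters that occur in them. Then $\dim Z\le r(2n+2)$, and every $\omega(w)$ lies in $\Lambda^2Z$. Pass to the free abelian group $A'=A/(A\cap Z)$. All the classes $\omega(w)$ vanish in $\Lambda^2A'_\qq$. For every field $\ff$, the $a_i$ span a subspace of $A'\otimes\ff$ of dimension at least
\begin{equation}\label{rank}
\ell-r-r(2n+2)=2.
\end{equation}

\vskip.1in
\noindent{\em Step 3: The unknowns are integers.} Fix $\mu\ge1$. Let $\alpha,\xi\co\qq^\ell\to A'_\qq$ be the linear maps that send the $i$th basis vector to $a_i$ and to $x_{\mu,i}$, respectively. The words of type (ii) give $x_{\mu,i}\wedge a_j+x_{\mu,j}\wedge a_i=0$ for all $i$ and $j$. Hence $\xi(v)\wedge\alpha(v)=0$ for every $v$.

So whenever $\alpha(v)\ne0$ there is a rational number $\kappa(v)$ with $\xi(v)=\kappa(v)\alpha(v)$. If $\alpha(v)$ and $\alpha(v')$ are independent, then expanding $\xi(v+v')$ shows that $\kappa(v)=\kappa(v+v')=\kappa(v')$. If they are nonzero and dependent, then by~\eqref{rank} there is a $v''$ with $\alpha(v'')$ independent of each, and again $\kappa(v)=\kappa(v')$. Thus $\kappa$ is a constant, which we call $k_\mu$. The vectors $v$ with $\alpha(v)\ne0$ span $\qq^\ell$, so
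$$x_{\mu,i}=k_\mu a_i\quad\text{in }A'_\qq,\text{ for all }i.$$

The $x_{\mu,i}$ lie in the lattice $A'$. If a prime $p$ divided the denominator of $k_\mu$, then every $a_i$ would lie in $pA'$. This contradicts~\eqref{rank} for the field with $p$ elements. So $k_\mu$ is an integer.

\vskip.1in
\noindent{\em Step 4: The equations hold.} By~\eqref{rank}, there are $i$ and $j$ with $a_i\wedge a_j\ne0$ in $\Lambda^2A'_\qq$. For each equation of $\cale$, the corresponding word of type (iii) gives
$$0=\sum_{\mu,\nu}c_{\mu\nu}\,x_{\mu,i}\wedge x_{\nu,j}=f(k)\,a_i\wedge a_j.$$
Hence $k_1,\ldots,k_n$ is an integer solution of $\cale$. This proves (2). \qed

\section{Decision Problems}

\begin{proof}[Proof of Theorem~\ref{mainthm}] A closed 3--manifold embeds in $\rr^4$ if and only if it embeds in $S^4$, so we may assume that $V$ is closed. Choose $r$ so that $H^2(V)$ is generated by $r$ elements.

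By the theorem of Davis, Putnam, Robinson and Matiyasevich~\cite{mat}, there is an integer polynomial $F(e,y_1,\ldots,y_j)$ such that the set $E$ of natural numbers $e$ for which $F(e,y)=0$ has an integer solution is recursively enumerable but not recursive. The complement of $E$ is therefore not recursively enumerable. Introduce a new unknown for each monomial in $y_1,\ldots,y_j$ of degree between 2 and $\deg F$, with an equation expressing it as a product of two unknowns of lower degree. This converts $F(e,y)=0$ into an equivalent system $\cale_e$ of degree at most two, whose number of unknowns does not depend on $e$.

Since $V$ contains a copy of $\rr^4$, Theorem~\ref{reduction} shows that $M_{\cale_e}$ embeds in $V$ if and only if $e\in E$. These manifolds are computable from $e$, and both statements follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{wild}] Ancel~\cite{anc} proved that, for $d\ge4$, every topological embedding of a $(d-1)$--manifold in a $d$--manifold can be approximated by locally flat embeddings. So a closed 3--manifold is homeomorphic to a subset of $\rr^4$ if and only if it has a locally flat embedding there. Now apply Theorem~\ref{mainthm}.
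\end{proof}

\begin{proof}[Proof of Corollary~\ref{hyp}] Ruberman~\cite{rub} proved that every closed 3--manifold $M$ is invertibly homology cobordant to a hyperbolic one. That is, there is a closed hyperbolic 3--manifold $M'$, smoothly embedded in $M\times(0,1)$, that cuts $M\times[0,1]$ into two homology cobordisms. Such an $M'$ can be found by searching through the subcomplexes of subdivisions of $M\times[0,1]$, since the homological condition can be checked and hyperbolicity of closed 3--manifolds is decidable~\cite{kup, man}.

Carry this out for $M=M_\cale$. We claim that $M'$ also has properties (1) and (2) of Theorem~\ref{reduction}. If $\cale$ has a solution, then $M\times[0,1]$ embeds in $\rr^4$, and hence so does $M'$. Conversely, suppose that $M'\subset V$, and let $W$ be one of the two homology cobordisms between $M'$ and $M$. Cut $V$ along $M'$ and insert $W\cup_M-W$. The resulting closed 4--manifold has the homology of $V$ and contains $M$, so $\cale$ has a solution. The proof of Theorem~\ref{mainthm} now applies with $M'$ in place of $M$.
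\end{proof}

\end{document}
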